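\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{$\blacksquare$\medskip}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\hfrak}{\mathfrak{h}}
\newcommand{\ot}{\otimes}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Kos}{\mathrm{Kos}}

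\begin{document}

\title{Cohomological finiteness via two-sided resolutions
for compact open subgroups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\bH$ be a simply connected, absolutely almost simple group over
$\F_q((t))$ which splits over an unramified extension, where $q=p^r$
and $p\ge5$ in type $G_2$. We prove that the compact open subgroups of
$\bH(\F_q((t)))$ are of type $\FP_\infty$, and that for split $\bH$ the
mod $p$ cohomology of $\bH(\F_q[[t]])$ vanishes in degrees $0<j<r$.
Both results come from resolving the layers of the coordinate ring of
the arc group by locally finite duals of BGG-like complexes of bimodules.
\end{abstract}

\section{Introduction}
Much of the cohomology theory of $p$-adic groups rests on a theorem of
M.~Lazard \cite{La}: a compact $p$-adic Lie group $K$ has a Noetherian
completed group algebra, and so $H^j(K,M)$ is finite for every finite
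module $M$ and every $j$. Over a local field of characteristic $p$ this
argument is not available. A group such as $\SL_2(\F_p[[t]])$ contains
infinite elementary abelian $p$-groups. Its completed group algebra is
not Noetherian, and all its open subgroups have infinite cohomological
dimension. For tori and for $\mathrm{PGL}_p$ even $H^1(K,\F_p)$ can be
infinite.

For simply connected simple groups there are positive results in degrees
one and two. Finite presentability in the isotropic case goes back to
A.~Lubotzky \cite{Lu}, and the anisotropic groups $\SL_1(D)$ were treated
by M.~Ershov \cite{Er}. The problem is whether Lazard's finiteness
theorem holds for these groups in all degrees. To our knowledge it has
been open from degree three on, even for the pro-$p$ Sylow subgroup of
$\SL_2(\F_p[[t]])$. The evidence points both ways. The complex Lie
algebra $t\gfrak[t]$ has finite dimensional homology in each degree, by
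the parabolic Bernstein-Gelfand-Gelfand (BGG) resolution of H.~Garland
and J.~Lepowsky \cite{GL}. On the other hand, the dense subgroup
$G(\F_q[t])$ of $G(\F_q[[t]])$ is not of type $\FP_\ell$, where $\ell$
is the rank of $G$ \cite{BW}.

Our main result, Theorem \ref{main}, gives an affirmative answer for all
simply connected, absolutely almost simple groups which split over an
unramified extension, with the proviso that $p\ge5$ in type $G_2$. This
includes the Chevalley groups and the groups $\SL_m(D)$ for all central
division algebras $D$ and all $m\ge1$. Every compact open subgroup of
such a group is of type $\FP_\infty$. Theorem \ref{vanish} adds that for
split $G$ and $q=p^r$ one has
\[
  H^j(G(\F_q[[t]]),\F_p)=0\qquad\mbox{for }0<j<r,
\]
independently of the rank. This is a counterpart of D.~Quillen's
vanishing theorem for $\mathrm{GL}_n(\F_q)$ \cite{Qu}. Groups which need
a ramified splitting field, and $G_2$ for $p=2,3$, are not covered.

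The method resembles a construction of I.~Heckenberger and S.~Kolb \cite{HK}. They
combine a BGG resolution with its image under the Chevalley involution
into a two-sided complex, and pass to the locally finite dual. The dual
is then analysed by means of weight filtrations, a dimension count, and
M.~Takeuchi's categorical equivalence \cite{Ta}. We work with
the arc group $\cG=G(k[[t]])$, where $k=\overline{\F}_p$. Global Weyl
modules take the place of generalized Verma modules, and the homogeneous
space is the one given by Lang's map. No theorem of \cite{HK} is needed.

Two circles of ideas enter. For finite Chevalley groups, the
combination of Lang's map with a filtration of the coordinate ring is due
to C.~Bendel, D.~Nakano, and C.~Pillen \cite{BNP}, and weight estimates
for Frobenius twists go back to \cite{CPSK}. The filtration which we use
is known in characteristic zero \cite{FKM}. It is an instance of an
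affine highest weight structure \cite{Kl}, and closely related results
on Weyl modules in characteristic $p$ are found in \cite{Kat}. We derive
the version we need from \cite{BMM} and \cite{CI}. The new difficulty,
compared with finite groups, is that each layer of the filtration is
infinite dimensional.

The simplest layer already shows how this difficulty is overcome. For
$G=\SL_2$ the Taylor coefficients of the four matrix entries span the
graded dual of $\mathrm{Mat}_2(k[t])$. This bimodule has the resolution
\[
 0\longrightarrow k^2[x]\ot k^2[y]\stackrel{x-y}{\longrightarrow}
 k^2[x]\ot k^2[y]\longrightarrow \mathrm{Mat}_2(k[t])\longrightarrow0 .
\]
Lang's map leads one to let $\cG$ act on the second tensor factor through
the Frobenius map. The homology of $k^2[x]\ot k^2[y]$ then turns out to
be, in each degree, a graded $k[x,y]$-module which is finitely generated
over $k[y]$. Because of the twist, the degree of $y$ is $q$ times that of
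$x$. So $y$ is the leading term of $x-y$, and the kernel and cokernel of
$x-y$ on such a module are finite dimensional. A typical example is
$k[x,y]/(y-x^q)$.

The paper is arranged as follows. Section \ref{prel} contains notation
and generalities on cohomology. In Section \ref{arc} we introduce the arc
group, quote the two results on Weyl modules which are used, and describe
the Frobenius maps attached to forms of $G$. The two-sided resolutions
and their locally finite duals are constructed in Section \ref{res}.
Section \ref{equiv} translates the cohomology of compact groups into
rational cohomology, and the main results are proved in Section
\ref{coh}. An appendix lists the notation.

\section{Preliminaries}\label{prel}
\subsection{Notations}\label{not}
Let $p$ be a prime and $k$ an algebraic closure of $\F_p$. Let $G$ be a
simple, simply connected algebraic group over $k$ with its split
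$\F_p$-structure. \emph{Throughout we assume that $p\ge5$ if $G$ is of
type $G_2$.} Fix a split maximal torus $T$ and a Borel subgroup
$B\supset T$. We write $R$ for the root system, $R^+$ for the roots of
$B$, $\alpha_1,\dots,\alpha_\ell$ for the simple roots, $W$ for the Weyl
group, and $P\supset P^+$ for the weights and the dominant weights. Let
$\theta$ be the highest root, $h$ the Coxeter number, and $2\rho^\vee$
the sum of the positive coroots. The complex simple Lie algebra with root
system $R$ is denoted by $\gfrak$, its Cartan subalgebra by $\hfrak$, and
its simple module of highest weight $\mu\in P^+$ by $V(\mu)$.

The formula
\[
  \|\mu\|=\max_{w\in W}\langle w\mu,\theta^\vee\rangle
\]
defines a norm which takes integer values on $P$ and is invariant under
all automorphisms of $R$. One has $\|\alpha\|\le2$ for $\alpha\in R$, and
$\|\lambda\|=\langle\lambda,\theta^\vee\rangle$ for $\lambda\in P^+$.
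Enumerate $P^+$ as $\lambda_0=0,\lambda_1,\lambda_2,\dots$ by increasing
norm, and by increasing value on $2\rho^\vee$ within a fixed norm. This
refines the dominance order. Put
$\pi_n=W\lambda_0\cup\dots\cup W\lambda_n$. Every weight of norm less
than $\|\lambda_n\|$ lies in $\pi_{n-1}$, and
\begin{equation}\label{top}
  \mu>\lambda_n\quad\Longrightarrow\quad\mu\notin\pi_n .
\end{equation}

For a graded vector space $M$ with finite dimensional components we write
$M^\vee$ for the graded dual and $\dim_zM=\sum_m\dim(M_m)z^m$.
Inequalities between such series are meant coefficientwise. If
$x=(x_1,\dots,x_d)$ are commuting operators on $M$, then
$\Kos(x;M)=M\ot\Lambda^\ast k^d$ is the Koszul cochain complex and
$H^a(x;M)$ is its cohomology. The latter is annihilated by all $x_s$.

\subsection{Continuous and rational cohomology}\label{gen}
Cohomology of profinite groups is continuous cohomology. A profinite
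group $K$ is of type $\FP_\infty$ (over $\Z_p$) if $\Z_p$ has a
resolution by finitely generated projective $\Z_p[[K]]$-modules. In that
case $H^j(K,M)$ is finite for all $j$ and all finite
$\Z_p[[K]]$-modules $M$. The property is shared by a group and its open
subgroups. A pro-$p$ group has it if and only if $H^j(K,\F_p)$ is finite
for all $j$. See \cite{SW} for these facts.

Modules over an affine group scheme $J$ over $k$ are rational modules,
and $H^\ast(J,-)$ is computed by the Hochschild complex. It commutes with
direct limits of modules, and it turns inverse limits of groups into
direct limits. For this reason the results which we quote from \cite{Ja}
for algebraic groups apply to the pro-algebraic groups below. We let
$J\times J$ act on $k[J]$ by
\[
  ((g,g')f)(x)=f(g'^{-1}xg).
\]
If $F$ is an endomorphism of $J$ and $Y$ is a $J\times J$-module, then
$Y_F$ denotes the $J$-module obtained by restriction along
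$g\mapsto(g,F(g))$.

\section{Arc groups}\label{arc}
\subsection{Definition of $\cG$ and of its hyperalgebra}\label{hyper}
The arc group $\cG$ is the affine group scheme with $\cG(C)=G(C[[t]])$
for every $k$-algebra $C$. It is the semidirect product of $G$ and the
kernel $\cG_+$ of the evaluation map $\cG\to G$. The Iwahori subgroup
$I\subset\cG$ is the preimage of $B$. Rescaling $t$ defines a grading of
$\cA=k[\cG]=k[\cG_+]\ot k[G]$. The homogeneous components of $k[\cG_+]$
are finite dimensional.

Let $x_\alpha$, $\alpha_i^\vee$ be a Chevalley basis of $\gfrak$. Define
$\Lambda_{i,m}\in U(\gfrak[t])$ by
\[
 \sum_{m\ge0}\Lambda_{i,m}u^m=
 \exp\Big(-\sum_{a\ge1}(\alpha_i^\vee t^a)u^a/a\Big).
\]
Garland's integral form $U_\Z\subset U(\gfrak[t])$ \cite{Ga} is generated
by the divided powers $(x_\alpha t^a)^{(m)}$. It has a triangular
decomposition $U_\Z=U_\Z^-U_\Z^0U_\Z^+$. Here $U^\pm_\Z$ have bases of
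ordered monomials in divided powers, and $U^0_\Z$ is the polynomial ring
in the $\Lambda_{i,m}$, $m\ge1$, over the ring $U_\Z(\hfrak)$ of integer
valued polynomials on $P$. For $\K\in\{k,\C\}$ put $D_\K=U_\Z\ot\K$. This
algebra is graded by the degree in $t$. It has an anti-involution
$\sigma$ which fixes $U^0_\Z$ and exchanges $(x_\alpha t^a)^{(m)}$ with
$(x_{-\alpha}t^a)^{(m)}$.

Comparison of bases on the big cell identifies $D_k$ with the algebra
$k[\cG_+]^\vee\ot\Dist(G)$ of distributions of finite degree on $\cG$.
As $D_k$ separates the elements of $\cA$, the submodules and
homomorphisms of $\cG$-modules are the same for $\cG$ and for $D_k$. As
$G$ is simply connected, all finite dimensional $\Dist(G)$-modules are
$G$-modules \cite[II.1.20]{Ja}. Hence $\cA$ is the locally finite part of
the graded dual of $D_k$, that is,
\begin{equation}\label{locfin}
 \cA=\{f\in D_k^\ast\,|\,f\mbox{ vanishes in large degrees, }
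 \dim(\Dist(G)f)<\infty\}.
\end{equation}

\subsection{Local Weyl modules}\label{weyl}
For $\lambda\in P^+$ the local Weyl module $W_\K(\lambda)$ is the graded
$D_\K$-module generated by a vector $v$ of weight $\lambda$ and degree
zero with the relations
\[
 (x_\alpha t^a)^{(m)}v=0,\qquad \Lambda_{i,m}v=0,\qquad
 x_{-\alpha}^{(m')}v=0
\]
for all $\alpha\in R^+$, $a\ge0$, $m\ge1$, all $i$, and
$m'>\langle\lambda,\alpha^\vee\rangle$. Consider the graded polynomial
ring
\[
 A_\lambda=\K[\Lambda_{i,m}\,|\,1\le i\le\ell,\;
 1\le m\le\langle\lambda,\alpha_i^\vee\rangle],\qquad
 \deg\Lambda_{i,m}=m .
\]
Put $w_\lambda(z)=\dim_zW_\C(\lambda)$ and $c_\lambda(z)=\dim_zA_\lambda$.
We use the following two results.

\begin{theorem}\label{quoted}
\begin{itemize}
\item[(i)] {\upshape\cite[Theorem 1.5.2]{BMM}} The module $W_k(\lambda)$
is finite dimensional, and $\dim_zW_k(\lambda)=w_\lambda(z)$.
\item[(ii)] {\upshape\cite{CI}} For $\mu\in P^+$ one has
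\[
 \dim_z\big(D_\C\ot_{U(\gfrak)}V(\mu)\big)=\sum_{\lambda\in P^+}
 [W_\C(\lambda):V(\mu)]_z\;w_\lambda(z)\,c_\lambda(z),
\]
where $[\,\cdot:V(\mu)]_z$ denotes the graded multiplicity.
\end{itemize}
\end{theorem}

Part (ii) is the numerical form of BGG reciprocity for current algebras,
combined with the formula $w_\lambda c_\lambda$ for the graded dimension
of a global Weyl module \cite{Na}. Part (i) is the only place where the
assumption on $G_2$ is used.

\subsection{Frobenius maps}\label{frob}
For a power $q$ of $p$ let $F_q$ be the Frobenius endomorphism of $\cG$
which raises the coefficients of power series to the $q$-th power. For
$c\in k^\times$ define an automorphism $\phi_c$ of $\cG$ and of $I$ by
\[
 \phi_c(g)(t)=\Ad(2\rho^\vee(c))\,g(c^{2h}t).
\]
It acts on the root subgroup of an affine root of height $m$ by the
scalar $c^{2m}$.

\begin{lemma}\label{forms}
Let $\bH$ be a simply connected group over $E=\F_q((t))$ with absolute
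root system $R$ which splits over an unramified extension. There is an
automorphism $\tau$ of $I$ such that $F=\tau F_q$ has the following
properties.
\begin{itemize}
\item[(i)] The group $I(k)^F$ is isomorphic to a compact open subgroup of
$\bH(E)$.
\item[(ii)] One has $F(T)=T$ and $\|F^\ast\mu\|=q\|\mu\|$ for $\mu\in P$.
\item[(iii)] One has $F\phi_c=\phi_{c^q}F$ for $c\in k^\times$.
\item[(iv)] The group $I$ is an inverse limit of smooth connected
algebraic groups over $\F_p$ on which $\tau$ acts.
\end{itemize}
\end{lemma}

\pf The Galois Frobenius of $k((t))/E$ stabilizes a split maximal torus
of $\bH$ over $k((t))$ and an alcove in its apartment \cite[1.10]{Ti}.
Identify $\bH$ with $G$ over $k((t))$ so that these correspond to $T$
and $I$. The Frobenius then has the form $\Ad(s)\tau F_q$, where
$s\in T_{\rm ad}(k[[t]])$ and $\tau=\Ad(t^\eta n)\gamma$ normalizes $I$.
Here $\eta$ is a coweight, $n\in G_{\rm ad}(k)$ normalizes $T$, and
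$\gamma$ is a diagram automorphism. By Lang's theorem for
$T_{\rm ad}(k[[t]])$ the identification can be changed so that $s=1$.
Now $I(k)^F$ is an Iwahori subgroup of $\bH(E)$, and (ii) is clear.

The automorphism $\tau$ permutes the affine root subgroups by linear
maps. It preserves heights because it permutes the simple affine roots.
Hence it commutes with $\phi_c$, which gives (iii). For (iv) take the
quotients by the Moy-Prasad filtration at the barycentre of the alcove.
\eop

\section{Two-sided resolutions}\label{res}
\subsection{The algebras $S^n$}\label{schur}
Let $S^n_\K$ be the quotient of $D_\K$ by the ideal generated by the
kernel of the evaluation map $U_\Z(\hfrak)\ot\K\to\K^{\pi_n}$. This is the
analog for $\cG$ of a generalized Schur algebra \cite{Do}. Its modules
are the $D_\K$-modules which are sums of weight spaces with weights in
$\pi_n$. The set of weights of such a module is $W$-stable. The elements
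$x_\alpha^{(m)}$ vanish in $S^n_\K$ for large $m$. By the triangular
decomposition, the homogeneous components of $S^n_\K$ are therefore
finite dimensional, and the image of $U_\Z$ is a lattice in each
component of $S^n_\C$. The reduction of this lattice to $k$ is a quotient
of $S^n_k$, since $U_\Z(\hfrak)$ maps onto $\Z^{\pi_n}$. Thus
\begin{equation}\label{semicont}
 \dim_zS^n_\C\le\dim_zS^n_k .
\end{equation}
Write $S=S^n_\K$ and $\lambda=\lambda_n$, and let $e\in S$ be the
idempotent which projects onto the weight $\lambda$. The kernel of
$S^n_\K\to S^{n-1}_\K$ is $SeS$, where $S^{-1}_\K=0$. The left module
$Se$ is the global Weyl module of highest weight $\lambda$.

\begin{proposition}\label{strat}
One has $eSe\cong A_\lambda$. The $A_\lambda$-modules $Se$ and $eS$ are
free of finite rank, and multiplication
$Se\ot_{A_\lambda}eS\to SeS$ is bijective.
\end{proposition}

\pf By (\ref{top}) and the triangular decomposition, $eSe$ is generated
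by the commuting elements $\Lambda_{i,m}e$. Again by (\ref{top}), and by
the $W$-invariance of $\pi_n$, one has $x_{-\alpha}^{(m)}e=0$ for
$\alpha\in R^+$ and $m>\langle\lambda,\alpha^\vee\rangle$. Garland's
identity \cite[Lemma 7.5]{Ga} gives
\[
 (x_{\alpha_i}t)^{(m)}x_{-\alpha_i}^{(m)}e=(-1)^m\Lambda_{i,m}e .
\]
So $eSe$ is a quotient of $A_\lambda$. Let $A_\lambda^+$ be the ideal of
elements of positive degree. The module $Se/SeA_\lambda^+$ is a quotient
of $W_\K(\lambda)$. Choose a graded complement $X\ni e$ of
$SeA^+_\lambda$ in $Se$, and take it to be a $\gfrak$-submodule if
$\K=\C$. Then $Se=XA_\lambda$ and $eS=A_\lambda\sigma(X)$. Hence
multiplication defines a surjection
\begin{equation}\label{surj}
 X\ot A_\lambda\ot\sigma(X)\longrightarrow SeS .
\end{equation}
By Theorem \ref{quoted}(i) one has $\dim_zX\le w_\lambda$, and so
$\dim_zSeS\le w_\lambda^2c_\lambda$. If equality holds, then
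(\ref{surj}) is bijective, and all claims follow.

Let first $\K=\C$. The functor $-\ot_{U(\gfrak)}V(\mu)$ is exact on
locally finite right $\gfrak$-modules, and (\ref{surj}) yields
\[
 \dim_z\big(SeS\ot_{U(\gfrak)}V(\mu)\big)\le
 [W_\C(\lambda):V(\mu)]_z\,w_\lambda c_\lambda .
\]
The module $S^n_\C\ot_{U(\gfrak)}V(\mu)$ is the largest quotient of
$D_\C\ot_{U(\gfrak)}V(\mu)$ with weights in $\pi_n$. In any fixed degree
these two modules agree for large $n$. Thus the left hand sides of the
inequalities, for all $n$, add up to
$\dim_z(D_\C\ot_{U(\gfrak)}V(\mu))$. By Theorem \ref{quoted}(ii) so do
the right hand sides. All the inequalities are therefore equalities.
Multiplying by $\dim V(\mu)$ and summing over $\mu$, one obtains
$\dim_zSeS=w_\lambda^2c_\lambda$.

For $\K=k$ it now follows from (\ref{semicont}) that
\[
 \sum_{i\le n}w_{\lambda_i}^2c_{\lambda_i}=\dim_zS^n_\C\le\dim_zS^n_k
 \le\sum_{i\le n}w_{\lambda_i}^2c_{\lambda_i}.
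\]
So equality holds for each layer of $S^n_k$. \eop

From now on $\K=k$. Let $a_1,\dots,a_d$ be the generators
$\Lambda_{i,m}$ of $A_\lambda$, and let $m_1,\dots,m_d$ be their degrees.
On $Se\ot eS$ we write $a_s$ for the action on $eS$ and $a'_s$ for the
action on $Se$. By Proposition \ref{strat} the elements $\xi_s=a_s-a_s'$
form a regular sequence on $Se\ot eS$. One obtains an exact sequence of
$D_k$-bimodules
\begin{equation}\label{twosided}
 0\to Se\ot eS\ot\Lambda^dk^d\to\dots\to Se\ot eS\ot\Lambda^1k^d\to
 Se\ot eS\to SeS\to0 .
\end{equation}
Its terms pair a highest weight module with its image under $\sigma$. It
plays the role of the BGG-like double complex of \cite{HK}.

\subsection{Locally finite duals}\label{duals}
With $S$, $e$, and $\lambda=\lambda_n$ as above, define
\[
 \cA^n=S^\vee,\qquad \nabla_\lambda=(eS)^\vee,\qquad
 \nabla'_\lambda=(Se)^\vee,\qquad Y_\lambda=(SeS)^\vee=\cA^n/\cA^{n-1}.
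\]
By (\ref{locfin}) the space $\cA^n$ is a subcoalgebra of $\cA$. Its
comodules are the $\cG$-modules with weights in $\pi_n$. Each element of
$\cA$ is a matrix coefficient of a finite dimensional module, and so
$\cA=\bigcup_n\cA^n$. The space $\nabla_\lambda$ is a direct summand of
$\cA^n$ for the first $\cG$-action, and $\nabla_\lambda'$ is one for the
second. The weights of both modules have norm at most $\|\lambda\|$. The
algebra $A_\lambda$ acts on both by $\cG$-module maps, and
$A^+_\lambda$ lowers degrees. Note that $Y_0=\nabla_0=\nabla'_0=k$.
Dualizing Proposition \ref{strat} and (\ref{twosided}) gives the
following.

\begin{cor}\label{dual}
\begin{itemize}
\item[(i)] The complex $\Kos(\xi;\nabla_\lambda\boxtimes\nabla'_\lambda)$
is a resolution of the $\cG\times\cG$-module $Y_\lambda$.
\item[(ii)] The complex $\Kos(a';\nabla'_\lambda)$ is a resolution of a
finite dimensional $\cG$-module.
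\item[(iii)] For the first action $Y_\lambda$ is a finite direct sum of
copies of $\nabla_\lambda$. For the second action it is a finite direct
sum of copies of $\nabla'_\lambda$.
\end{itemize}
\end{cor}

\begin{proposition}\label{onesided}
One has $H^j(\cG,k)=0$ for $j>0$. Let $J\in\{\cG,I\}$ and
$Z\in\{\nabla_\lambda,\nabla'_\lambda\}$, and let $N$ be a $J$-module.
\begin{itemize}
\item[(i)] If $\dim N<\infty$, then $\dim H^j(J,N\ot Z)<\infty$ for all
$j$.
\item[(ii)] If all weights of $N$ have norm less than $\|\lambda\|$, then
$H^j(J,N\ot Z)=0$ for all $j$.
\end{itemize}
\end{proposition}

\pf By passing to direct limits we may assume that $\dim N<\infty$. We
treat $Z=\nabla_\lambda$. The other case is the same, with left and right
interchanged and $\pi_n$ replaced by $-\pi_n$.

Let $J=\cG$ and $M=N^\ast$, so that $H^j(\cG,N\ot Z)=\Ext^j_\cG(M,Z)$.
Let $\cC_n$ be the category of $\cA^n$-comodules. By Corollary
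\ref{dual}(iii) there is an exact sequence
\begin{equation}\label{step}
 0\longrightarrow\cA^{n-1}\longrightarrow\cA^n\longrightarrow
 \nabla_{\lambda_n}\oplus\dots\oplus\nabla_{\lambda_n}\longrightarrow0 .
\end{equation}
It is an injective resolution of $\cA^{n-1}$ in $\cC_n$. For
$M\in\cC_n$ one has $\Hom(M,\cA^n)=M^\ast$ and
$\Hom(M,\nabla_{\lambda_n})=(eM)^\ast$. If $M\in\cC_{n-1}$, then $eM=0$,
and therefore $\Ext^j_{\cC_n}(M,\cA^{n-1})=0$ for $j>0$. The injective
objects of $\cC_{n-1}$ are summands of sums of copies of $\cA^{n-1}$, so
they are acyclic for $\Hom_{\cC_n}(M,-)$. Hence the groups $\Ext^j(M,-)$
formed in $\cC_{n-1}$ and in $\cC_n$ agree on $\cC_{n-1}$. The cobar
complex of $\cA$ is the union of those of the $\cA^n$. Consequently
\[
 \Ext^j_\cG(M,M')=\Ext^j_{\cC_n}(M,M')\qquad\mbox{for }M,M'\in\cC_n .
\]
For $n=0$ this proves the first claim. It also proves (ii), because there
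$M\in\cC_{n-1}$ for $\lambda=\lambda_n$.

For (i) it suffices to show that $\Ext^j_\cG(M,\cA^n)$ is finite
dimensional for all $j$ and $n$. For large $n$ one has $M\in\cC_n$, and
the only nonzero group is $\Hom(M,\cA^n)=M^\ast$. The assertion for $n$
implies the one for $n-1$ by (\ref{step}), since $\nabla_{\lambda_n}$ is
a summand of $\cA^n$.

For $J=I$ we may assume that $N$ is a character $\chi$. There is a
spectral sequence \cite[I.4.5, I.4.8]{Ja}
\[
 H^a(\cG,H^b(G/B,\chi)\ot Z)\Longrightarrow H^{a+b}(I,\chi\ot Z).
\]
The modules $H^b(G/B,\chi)$ are finite dimensional. By the strong linkage
principle \cite[II.6.13]{Ja} the highest weights $\mu$ of their
composition factors satisfy $\|\mu\|+\|\rho\|=\|\mu+\rho\|\le
\|\chi\|+\|\rho\|$, where $\rho$ is the half sum of the positive roots.
So all their weights have norm at most $\|\chi\|$, and the case $J=\cG$
applies. \eop

\section{Categorical equivalence and Lang's map}\label{equiv}
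The following lemma is the pro-algebraic form of the starting point of
\cite{BNP}.

\begin{lemma}\label{lang}
Let $J$ be an inverse limit of smooth connected affine algebraic groups
$J_m$ over $k$, with surjective transition maps. Let $F$ be given by
compatible surjective endomorphisms of the $J_m$ with zero differential.
Then for every $J$-module $N$ one has
\[
 H^\ast(J(k)^F,N)\cong H^\ast(J,k[J]_F\ot N).
\]
\end{lemma}

\pf Assume first that $J$ is algebraic, and put $K=J(k)^F$. By the
Lang-Steinberg theorem the map $L(g)=F(g)^{-1}g$ identifies
$K\backslash J$ with $J$. As $L(xg)=F(g)^{-1}L(x)g$, it identifies
$k[J]_F\ot N$ with the module induced from the $K$-module $N$. The
quotient $K\backslash J$ is affine. Hence induction is an equivalence
between $K$-modules and $J$-covariant $k[K\backslash J]$-modules
\cite[Theorem 1]{Ta}, and in particular it is exact. Shapiro's lemma
\cite[I.4.6]{Ja} gives the claim. The isomorphism is given by restriction
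to $K$ followed by evaluation at $1$. It is therefore compatible with
inflation, and the general case follows by taking direct limits. \eop

\section{Cohomology of compact open subgroups}\label{coh}
\subsection{Weight estimates}
\begin{lemma}\label{estimate}
Let $(J,F)$ be either $(\cG,F_q)$, or $(I,F)$ with $F$ as in Lemma
\ref{forms}. Let $N$ be a $J$-module whose weights have norm at most $c$.
Then
\[
 H^j(J,N\ot F^\ast\nabla'_\lambda)=0\qquad\mbox{for }
 j<\|\lambda\|-\lfloor c/q\rfloor .
\]
\end{lemma}

\pf Write $q=p^r$. The kernel $J_r$ of $F$ is the $r$-th Frobenius kernel
of $J$, and $F$ identifies $J/J_r$ with $J$. Thus
$H^b(J_r,N)=F^\ast N_b$ for some $J$-module $N_b$. The
Lyndon-Hochschild-Serre spectral sequence takes the form
\[
 H^a(J,N_b\ot\nabla'_\lambda)\Longrightarrow
 H^{a+b}(J,N\ot F^\ast\nabla'_\lambda).
\]
To bound the weights of $H^b(J_r,N)$ we may replace $N$ by a finite
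dimensional submodule and $J$ by an algebraic quotient. Filter the
Hochschild complex of $J_r$ by powers of the augmentation ideal
\cite[I.9.13--14]{Ja}. This exhibits the $T$-module $H^\ast(J_r,N)$ as a
subquotient of the tensor product of $N$ with a graded commutative
algebra. That algebra is generated in degree one by the Frobenius twists
$\mathrm{Lie}(J)^{\ast(i)}$, $0\le i<r$, and, for odd $p$, in degree two
by the $\mathrm{Lie}(J)^{\ast(i)}$, $1\le i\le r$. The weights of these
generators have norm at most $2p^{r-1}\le q$ and $2q$, respectively. So
the weights of $H^b(J_r,N)$ have norm at most $c+qb$, and those of $N_b$
have norm at most $\lfloor c/q\rfloor+b$. For $b\le j$ this is less than
$\|\lambda\|$, and Proposition \ref{onesided}(ii) applies. \eop

\subsection{Finiteness}
In this subsection $F$ is the endomorphism of $I$ from Lemma \ref{forms},
and $\chi$ is a character of $T$, regarded as an $I$-module. For
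$\lambda\in P^+$ put
\[
 M^b_\lambda=H^b(I,\nabla_\lambda\ot F^\ast\nabla'_\lambda\ot\chi).
\]
This is a module over $\cR=k[a_1,\dots,a_d,a'_1,\dots,a'_d]$. Let
$A'=k[a'_1,\dots,a'_d]$. Corollary \ref{dual}(i) provides a first
quadrant spectral sequence
\begin{equation}\label{ss}
 H^a(\xi;M^b_\lambda)\Longrightarrow H^{a+b}(I,(Y_\lambda)_F\ot\chi).
\end{equation}

\begin{lemma}\label{artin}
The $A'$-module $M^b_\lambda$ is Artinian for all $b$.
\end{lemma}

\pf By Corollary \ref{dual}(ii) there are a finite dimensional $I$-module
$N$ and a spectral sequence
\[
 E_2^{a,b}=H^a(a';M_\lambda^b)\Longrightarrow
 H^{a+b}(I,\nabla_\lambda\ot N).
\]
Its limit is finite dimensional in each degree by Proposition
\ref{onesided}(i). Assume that the claim holds for all $b'<b$. Then the
spaces $E_2^{a,b'}$ are Artinian $A'$-modules annihilated by all $a'_s$,
so they are finite dimensional. The differentials starting at position
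$(0,b)$ end in subquotients of these spaces. Hence $E_2^{0,b}$ is finite
dimensional. But $E_2^{0,b}$ is the socle of $M_\lambda^b$, and the
$a'_s$ act locally nilpotently on $M^b_\lambda$. Therefore $M^b_\lambda$
embeds into a finite direct sum of copies of the injective hull
$(A')^\vee$ of $k$, which is Artinian. \eop

\begin{proposition}\label{layer}
The space $H^j(I,(Y_\lambda)_F\ot\chi)$ is finite dimensional for all $j$
and $\lambda$. For fixed $j$ it is zero for all but finitely many
$\lambda$.
\end{proposition}

\pf Let $c\in k^\times$ act on $\nabla_\lambda$ and on $\nabla'_\lambda$
by the rescaling $t\mapsto c^{2h}t$ followed by the element
$2\rho^\vee(c)$ of $T$. These actions are compatible with the
automorphisms $\phi_c$ of $I$. By Lemma \ref{forms}(iii), letting $c$ act
on $F^\ast\nabla'_\lambda$ as $c^q$ acts on $\nabla'_\lambda$ is
compatible with $\phi_c$ as well. Let $c$ act trivially on $\chi$. One
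obtains a grading of the Hochschild complex, and hence of $M^b_\lambda$.
With the appropriate choice of sign, $M_\lambda^b$ is a graded
$\cR$-module for the grading
\[
 \deg a_s=2hm_s,\qquad \deg a'_s=2hqm_s .
\]
By Lemma \ref{artin} its graded dual is finitely generated over $A'$. The
graded ring $\overline\cR=\cR/\mathrm{Ann}(M^b_\lambda)$ embeds into the
ring of $A'$-linear endomorphisms of this dual, so it is finite over
$A'$. Hence there is an $m$ such that every homogeneous element of
$\overline\cR$ of degree greater than $m$ can be written as
$\sum_sa'_sy_s$ with homogeneous $y_s$. Modulo the $\xi_s$ this element
equals $\sum_sa_sy_s$, and all terms of the latter sum have smaller
degree. By induction $\overline\cR/(\xi_1,\dots,\xi_d)$ is spanned by
elements of degree at most $m$, and so it is finite dimensional.

Now $H^a(\xi;M^b_\lambda)$ is an Artinian module over this finite
dimensional algebra. It is therefore finite dimensional, and (\ref{ss})
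proves the first claim.

By Lemma \ref{estimate}, applied to $N=\nabla_\lambda\ot\chi$, one has
$M^b_\lambda=0$ for all $b\le j$ as soon as
$\|\lambda\|-(\|\lambda\|+\|\chi\|)/q>j$. This inequality holds for all
but finitely many $\lambda$, and (\ref{ss}) proves the second claim. \eop

\begin{cor}\label{wholeA}
The space $H^j(I,\cA_F\ot V)$ is finite dimensional for all $j$ and all
finite dimensional $I$-modules $V$.
\end{cor}

\pf As $V$ has a filtration by characters, we may assume that $V=\chi$.
By Proposition \ref{layer} the spaces $H^j(I,\cA^n_F\ot\chi)$ are finite
dimensional, and the maps between consecutive ones are surjective for
large $n$. Their direct limit is $H^j(I,\cA_F\ot\chi)$. \eop

It remains to pass from the coordinate ring of $\cG$ to that of $I$.

\begin{lemma}\label{toI}
The space $H^j(I,k[I]_F\ot\chi)$ is finite dimensional for all $j$.
\end{lemma}

\pf Let $M$ be a finitely generated $k[G]$-module with a compatible
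action of $B\times B$. Then $\cA\ot_{k[G]}M$ is an $I\times I$-module,
and we put
\[
 \mathcal H^j(M)=H^j\big(I,(\cA\ot_{k[G]}M)_F\ot\chi\big).
\]
As $\cA$ is free over $k[G]$, short exact sequences of such modules $M$
give long exact sequences. We show that $\mathcal H^j(M)$ is always
finite dimensional. The lemma is the case $M=k[B]$.

For $M=k[G]\ot V$, with $V$ a finite dimensional $B\times B$-module, the
assertion is Corollary \ref{wholeA}. Every $M$ is a quotient of a module
of this form. If $M$ is projective over $k[G]$, apply this remark to the
dual of $M$ and dualize again. One obtains an exact sequence
$0\to M\to k[G]\ot V\to M'\to0$ with $M'$ projective, and hence an exact
sequence
\[
 \mathcal H^{j-1}(M')\longrightarrow\mathcal H^j(M)\longrightarrow
 \mathcal H^j(k[G]\ot V).
\]
Induction on $j$ settles all projective $M$. As $G$ is smooth, every $M$
has finite projective dimension. Induction on this dimension completes
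the proof. \eop

We can now prove the main result.

\begin{theorem}\label{main}
Let $E$ be a local field of characteristic $p$. Let $\bH$ be a simply
connected, absolutely almost simple group over $E$ which splits over an
unramified extension. If $\bH$ is of type $G_2$, assume that $p\ge5$.
Then every compact open subgroup $K$ of $\bH(E)$ is of type $\FP_\infty$.
In particular, $H^j(K,M)$ is finite for all $j$ and all finite
$\Z_p[[K]]$-modules $M$.
\end{theorem}

\pf Write $E=\F_q((t))$, choose $F$ as in Lemma \ref{forms}, and put
$K_0=I(k)^F$. By Lemmas \ref{lang} and \ref{toI} the spaces
$H^j(K_0,\chi)$ are finite dimensional for all characters $\chi$ of $T$.
The group $K_0$ is the semidirect product of the finite group $T(k)^F$
and the pro-$p$ group $K_1$ of $F$-fixed points in the pro-unipotent
radical of $I$. The $K_0$-module induced from the trivial $K_1$-module
$k$ is the direct sum of the characters of $T(k)^F$, and each of these
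extends to $T$. By Shapiro's lemma $H^j(K_1,\F_p)\ot k=H^j(K_1,k)$ is
finite dimensional for all $j$. Thus $K_1$ is of type $\FP_\infty$, see
Section \ref{gen}. Every compact open subgroup of $\bH(E)$ is
commensurable with $K_1$. \eop

\subsection{Vanishing}
For the group $G(\F_q[[t]])$ the same resolutions give an explicit
vanishing range. The point is to split $F_q$ into $r$ copies of $F_p$,
each of which contributes at least one to the cohomological degree.

\begin{theorem}\label{vanish}
Let $G$ be as in Section \ref{not} and let $q=p^r$. Then
\[
 H^j(G(\F_q[[t]]),\F_p)=0\qquad\mbox{for }0<j<r .
\]
\end{theorem}

\pf Define an endomorphism $\Phi$ of $\cG^r$ by
\[
 \Phi(g_1,\dots,g_r)=(F_pg_r,F_pg_1,\dots,F_pg_{r-1}).
\]
Its group of fixed points is isomorphic to $G(\F_q[[t]])$. By Lemma
\ref{lang} we have to show that $H^j(\cG^r,(\cA^{\ot r})_\Phi)=0$ for
$0<j<r$. The module $\cA^{\ot r}$ has an exhaustive ascending filtration
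with quotients $Y_{\mu_1}\ot\dots\ot Y_{\mu_r}$, where the $\mu_i$ run
through $P^+$. It suffices to prove the vanishing for each quotient.

By Corollary \ref{dual}(i) the module
$(Y_{\mu_1}\ot\dots\ot Y_{\mu_r})_\Phi$ has a right resolution by finite
direct sums of copies of the outer tensor product of the $\cG$-modules
\[
 Z_i=\nabla_{\mu_i}\ot F_p^\ast\nabla'_{\mu_{i+1}},\qquad i\in\Z/r .
\]
By the K\"unneth formula it is enough to show that
$\bigotimes_iH^\ast(\cG,Z_i)$ vanishes in degrees $0<j<r$. There are
three cases.

If all $\mu_i$ are zero, then all $Z_i$ are trivial, and the cohomology
is concentrated in degree zero by Proposition \ref{onesided}.

If some but not all $\mu_i$ are zero, choose $i$ such that $\mu_i\neq0$
and $\mu_{i+1}=0$. Then $Z_i=\nabla_{\mu_i}$, and $H^\ast(\cG,Z_i)=0$ by
Proposition \ref{onesided}(ii).

Finally, assume that no $\mu_i$ is zero. By Lemma \ref{estimate} the
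space $H^\ast(\cG,Z_i)$ vanishes in degrees less than
$\|\mu_{i+1}\|-\lfloor\|\mu_i\|/p\rfloor$. So the tensor product vanishes
in degrees less than
\[
 \sum_{i\in\Z/r}\big(\|\mu_i\|-\lfloor\|\mu_i\|/p\rfloor\big).
\]
Each summand is at least one. \eop

\begin{remark}\upshape
The range is sharp for $G=\SL_2$ and $p\in\{2,3\}$. Indeed, $G(\F_q)$ is
a retract of $G(\F_q[[t]])$, and in positive degrees its mod $p$
cohomology is $H^\ast(\F_q,\F_p)^{T(\F_q)}$. Over $k$ the product of the
$r$ eigenvectors in $H^1(\F_q,k)$ is a nonzero invariant of degree $r$.
\end{remark}

The two theorems combine to a global statement. It contrasts with the
behaviour of $G(\F_q[t])$ mentioned in the introduction.

\begin{cor}
Let $\widehat{\mathcal O}$ be the profinite completion of the ring
$\F_q[t]$. Then $H^j(G(\widehat{\mathcal O}),\F_p)$ is finite for all $j$.
\end{cor}

\pf The group $G(\widehat{\mathcal O})$ is the product of the groups
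$G(\mathcal O_v)$ over all primes $v$ of $\F_q[t]$, and $\mathcal O_v$ is
a power series ring over the residue field at $v$. Only finitely many
residue fields have at most $p^j$ elements. By Theorem \ref{vanish} and
the K\"unneth formula, the factors belonging to the other primes do not
contribute in degree $j$. Theorem \ref{main} applies to each of the
remaining factors. \eop

\section{Appendix: Commonly used notation}
\begin{tabbing}
Section \ref{not}:\hspace{2cm}\=\\
$\|\mu\|$\> $\max_{w\in W}\langle w\mu,\theta^\vee\rangle$\\
$\lambda_n$, $\pi_n$\> enumeration of $P^+$ and the set
$W\lambda_0\cup\dots\cup W\lambda_n$\\
$M^\vee$, $\dim_zM$\> graded dual and graded dimension\\
$\Kos(x;M)$\> Koszul complex, with cohomology $H^a(x;M)$\\[1ex]
Section \ref{gen}:\>\\
$Y_F$\> restriction of $Y$ along $g\mapsto(g,F(g))$\\[1ex]
Section \ref{arc}:\>\\
$\cG$, $I$, $\cA$\> arc group, Iwahori subgroup, and $k[\cG]$\\
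$D_\K$, $\sigma$\> hyperalgebra of $\gfrak[t]$ and its anti-involution\\
$W_\K(\lambda)$, $A_\lambda$\> local Weyl module and polynomial ring\\
$w_\lambda$, $c_\lambda$\> their graded dimensions\\
$F_q$, $F$, $\phi_c$\> Frobenius maps and grading automorphisms\\[1ex]
Section \ref{res}:\>\\
$S=S^n_\K$, $e$\> quotient of $D_\K$ with weights in $\pi_n$, idempotent
of $\lambda_n$\\
$a_s$, $a'_s$, $\xi_s$\> the two actions of a generator of $A_\lambda$
and their difference\\
$\cA^n$, $Y_\lambda$\> graded duals of $S$ and $SeS$\\
$\nabla_\lambda$, $\nabla'_\lambda$\> graded duals of $eS$ and $Se$
\end{tabbing}

\end{document}
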